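# ON VERY WEAK SOLUTIONS OF THE STEADY NAVIER–STOKES EQUATIONS WITH SCALE-INVARIANT BOUNDS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

This paper concerns singularities of the unforced steady Navier–Stokes equations
$$-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0. \tag{1}$$
As in Šverák's paper [Sv], a *very weak solution* is a divergence-free field $u\in L^2_{\rm loc}$ with $\int(u\cdot\Delta\varphi+u\otimes u:\nabla\varphi)=0$ for all divergence-free test fields $\varphi$.

The equations are invariant under $u(x)\to\rho u(\rho x)$. Šverák classified the $(-1)$-homogeneous solutions which are smooth in $\mathbb R^n\setminus\{0\}$, $n\ge3$, and found that none of them gives a singular very weak solution in $\mathbb R^n$. He regarded this as a first step in the regularity theory of very weak solutions. Such solutions may appear as blow-up limits, in which scale-invariant bounds survive but the energy estimate is lost. We ask whether scale-invariant information alone gives regularity.

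We begin with $n=3$. Let $a_1,\dots,a_4$ be the points $(\pm1,\pm1,0)$. For $1/5\le\lambda<1/4$ consider the four-corner Cantor set
$$\Sigma=\Big\{\sum_{k\ge0}\lambda^ka_{i_k}:\ i_k\in\{1,2,3,4\}\Big\},\qquad d(x)=\operatorname{dist}(x,\Sigma).$$
Its Hausdorff dimension is $D=\log4/\log(1/\lambda)<1$.

**Theorem 1.** *There are absolute constants $c,C>0$ and $D_0<1$ such that the following holds whenever $D_0<D<1$.*

*(i) There is a very weak solution $u\in L^2(\mathbb R^3)$ of (1) in $\mathbb R^3$, smooth outside $\Sigma$, with*
$$|u|\le\frac{C(1-D)}{d\,(1+d)} \tag{2}$$
*and*
$$c(1-D)\le\frac1r\int_{B(x,r)}|u|^2\le C(1-D)\qquad(x\in\Sigma,\ 0<r\le1). \tag{3}$$
*In particular, every point of $\Sigma$ is singular.*

*(ii) A very weak solution in $\mathbb R^3$ with $|u|\le c(1-D)/d$ vanishes identically.*

Thus for every $\varepsilon>0$ there is a solution with $|u|\le\varepsilon/\operatorname{dist}(x,\Sigma)$ whose singular set $\Sigma$ is non-empty, compact and of zero length. By (ii), the amplitude in (2) has the optimal order.

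In dimension $n=2$ the space $L^2$ is itself scale-invariant, and the answer is the opposite one. We prove that *every very weak solution in a planar domain is smooth* (Theorem 2 in Section 4). This is the endpoint case left open in [Sv, Section 2].

Finally, we remove the smoothness assumption from the problem of homogeneous solutions (Theorem 3 in Section 5). *Every non-zero $(-1)$-homogeneous very weak solution in $\mathbb R^3\setminus\{0\}$ is a Landau solution, whereas for each $n\ge4$ there are non-zero $(-1)$-homogeneous very weak solutions in all of $\mathbb R^n$.*

I do not settle the question of [Sv] in which the singular set is a single point of $\mathbb R^3$ and the constant in the bound $C/|x|$ is large. See Section 6.

## 2. Singularities of very weak solutions.

For $n\ge3$, very weak solutions in $L^n_{\rm loc}$ are smooth, and isolated singularities of size $o(1/|x|)$ are removable [KK]. For $n\ge4$ a solution in $\mathbb R^n\setminus\{0\}$ bounded by $C/|x|$ vanishes, whatever the constant [BGLWX]. For $n\ge5$ the same holds with the distance to a line in place of $|x|$ [GLWX].

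Without such bounds, regularity is known to fail. Convex integration gives non-smooth steady solutions in $L^2$ for $n\ge4$ [Lu] and for $n=3$ [CL], even with compact support [Z]. Steady solutions in critical Besov spaces and in Besov spaces of negative order are constructed in [F] and [CH], and [CH] also contains a uniqueness theorem in an endpoint critical space. As far as I know, none of these constructions gives a scale-invariant pointwise bound outside a closed null set.

On the two-dimensional torus, steady solutions in the Lorentz space $L^{2,1}$ are trivial [LR]. There are non-trivial generalized solutions in $\bigcap_{q<2}L^q$ [ABGN], and the case of $L^2$ is raised there again.

The proofs below do not use convex integration. They rest on the following observation. If the stress $u\otimes u$ is concentrated at a small scale, then at larger scales it drives a Stokes flow. That flow has its own stress, whose trace-free part may reinforce the original one. In dimension three it does, and a small gain of this kind at each scale makes up for the deficit $1-D$ in the dimension of $\Sigma$. In dimension two the gain is exactly zero. This cancellation lies behind the remark in [Sv, Section 5] that the planar perturbation series breaks down only at its third term. We turn it into an estimate.

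Theorem 1 has a scalar antecedent in the construction of solutions of $\Delta u+u^q=0$ with prescribed singular sets, for exponents at or above the removability threshold [P], [MP].

Throughout, $\mathcal KF=K*F$ denotes the velocity in the Stokes problem
$$-\Delta u+\operatorname{div}F+\nabla p=0,\qquad\operatorname{div}u=0\quad\text{in }\mathbb R^n .$$
The kernel $K$ is smooth away from the origin and homogeneous of degree $1-n$. It annihilates the identity matrix.

## 3. Proof of Theorem 1.

Set $\delta=1-4\lambda$. Since $\lambda^{1-D}=4\lambda$, the numbers $\delta$ and $1-D$ are comparable. In this section all constants are independent of $\lambda$.

Let $S_ix=a_i+\lambda x$. For a word $w=i_1\dots i_k$, possibly empty, let
$$S_w=S_{i_1}\circ\dots\circ S_{i_k},\qquad r_w=\lambda^k,\qquad\Sigma_w=S_w\Sigma .$$
We rescale vector fields $\phi$ and matrix fields $G$ by
$$\phi_w(x)=r_w^{-1}\phi(S_w^{-1}x),\qquad G_w(x)=r_w^{-2}G(S_w^{-1}x).$$
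Then $\mathcal K(G_w)=(\mathcal KG)_w$ and $\int G_w=r_w\int G$. We look for $u$ in the form $\sum_w(\mathcal KG)_w$, with a single unknown profile $G$.

*Lemma 1.* *A ball of radius $\rho\ge\lambda^k$ meets at most $C(\rho/\lambda^k)^D$ of the sets $\Sigma_w$ with $|w|=k$. Moreover,*
$$\int_{B(x,\rho)}d^{-\alpha}\le\frac{C\rho^{3-\alpha}}{3-D-\alpha}\qquad(0\le\alpha\le2,\ \rho>0), \tag{4}$$
$$\int_{\mathbb R^3}\frac{d(y)^{-\alpha}}{|x-y|^2}\,dy\le\frac{C\,d(x)^{1-\alpha}}{3-D-\alpha}\qquad(3/2\le\alpha\le2). \tag{5}$$

*Proof.* We have $\Sigma\subset[-4/3,4/3]^2\times\{0\}$, so the four sets $\Sigma_i$ are at least $4/3$ apart. If $\lambda^{j+1}<\rho\le\lambda^j$ with $0\le j\le k$, the ball therefore meets at most one set of generation $j$, and at most $4^{k-j}=\lambda^{(j-k)D}$ sets of generation $k$. For $\rho>1$ we use the total number $4^k=\lambda^{-kD}$.

It follows that $|\{d<t\}\cap B(x,\rho)|\le Ct^3(\rho/t)^D$ for $t\le\rho$, which gives (4). In (5), the ball $|y-x|<d(x)/2$ contributes at most $Cd(x)^{1-\alpha}$. On the dyadic annuli outside it we apply (4) and sum. ∎

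*Lemma 2.* *Let $\beta\in\{0,1/2\}$ and $|\phi|\le d^{-1/2}(1+d)^{-3/2-\beta}$. Then*
$$\sum_w|\phi_w|\le\frac{C}{1-4\lambda^{1+\beta}}\;\omega,\qquad\text{where }\ \omega=\frac1{d(1+d)} .$$
*The constant is thus $C/\delta$ for $\beta=0$, and it is bounded for $\beta=1/2$.*

*Proof.* Fix $x\notin\Sigma$ and a generation $k$. Write $r=\lambda^k$ and $d_w=\operatorname{dist}(x,\Sigma_w)\ge d$. Then
$$|\phi_w(x)|\le r^{-1}(d_w/r)^{-1/2}(1+d_w/r)^{-3/2-\beta}.$$
If $d\ge1$, generation $k$ contributes at most $(4\lambda^{1+\beta})^kd^{-2}$, and we are done. Let $d<1$.

Suppose first that $r\ge d$. At most $C$ words have $d_w\le r$, and each contributes at most $(rd)^{-1/2}$. At most $C2^j$ words have $2^jr<d_w\le2^{j+1}r$, and each contributes at most $4^{-j}/r$. So generation $k$ contributes at most $C(rd)^{-1/2}$. The sum over these generations is at most $C/d$.

Suppose next that $r<d$. At most $C(2^jd/r)^D$ words have $2^jd\le d_w<2^{j+1}d$, and each contributes at most $r^{-1}(r/(2^jd))^{2+\beta}$. So generation $k$ contributes at most $Cd^{-1}(r/d)^{1+\beta-D}$. These terms form a geometric series with ratio $\lambda^{1+\beta-D}=4\lambda^{1+\beta}$. ∎

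Let $\Gamma$ be the group generated by the coordinate reflections and the rotation by $\pi/2$ about the $x_3$-axis. It permutes the points $a_i$. Let $Y$ be the Banach space of matrix fields with $g(Ox)=Og(x)O^T$ for $O\in\Gamma$ and
$$\|g\|=\operatorname{ess\,sup}\ d^{3/2}(1+d)^{5/2}|g|<\infty .$$
By (4), $\|g\|_{L^1}\le C\|g\|$. By symmetry, $\int g$ equals $s(g)E$ plus a multiple of the identity, where
$$E=e_3\otimes e_3,\qquad s(g)=\int\Big(g_{33}-\frac{g_{11}+g_{22}}2\Big).$$

For $g\in Y$ we have
$$|\mathcal Kg|\le C\|g\|\,d^{-1/2}(1+d)^{-3/2-\beta}, \tag{6}$$
with $\beta=0$ in general and with $\beta=1/2$ if $\int g=0$. For $|x|\le10$ this is (5). For $|x|>10$ we split the integral at $|y|=|x|/2$ and use $|g|\le C\|g\||y|^{-4}$ for $|y|\ge5$. This gives $\mathcal Kg(x)=K(x)\int g+O(\|g\||x|^{-3}\log|x|)$, and hence (6).

Define
$$V[g]=\delta\sum_w(\mathcal Kg)_w .$$
Let $\chi$ be the indicator function of a ball $B(0,\eta)$, normalized to have integral one. The small absolute constant $\eta$ will be fixed in Lemma 3. Put $U=V[E\chi]$. We write $g$ as $\chi\int g$ plus a field of mean zero, and apply (6) and Lemma 2 to both parts. The result is
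$$|U|\le C\omega,\qquad |V[g]-s(g)U|\le C\delta\|g\|\,\omega . \tag{7}$$

For $g,g'\in Y$, with $V=V[g]$ and $V'=V[g']$, let
$$\mathcal B(g,g')=V\otimes V'-\sum_{i=1}^4V_i\otimes V_i' .$$
We have $V=\phi+\sum_iV_i$ with $\phi=\delta\mathcal Kg$, and similarly for $V'$. Therefore
$$\mathcal B(g,g')=\sum_{i\ne j}V_i\otimes V'_j+\phi\otimes V'+V\otimes\phi'-\phi\otimes\phi' .$$
By (6) and (7), the last three terms have norm at most $C\delta\|g\|\|g'\|$. If $i\neq j$, every point is at distance at least $2/3$ from one of the sets $\Sigma_i,\Sigma_j$. Hence any two fields with $|W|,|W'|\le\omega$ satisfy
$$|W_i|\,|W'_j|\le C\omega\,(1+d)^{-2}\le Cd^{-3/2}(1+d)^{-5/2}.$$
All these operations commute with $\Gamma$. So $\mathcal B$ maps $Y\times Y$ to $Y$, and (7) gives
$$\mathcal B(g,g')=s(g)s(g')\,g_*+\mathcal E(g,g'),\qquad g_*=\sum_{i\ne j}U_i\otimes U_j, \tag{8}$$
where $\|g_*\|\le C$ and $\mathcal E$ is bilinear with norm at most $C\delta$.

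The next lemma is the gain described in Section 2.

*Lemma 3.* *If $\eta$ is small enough, then $s_*=s(g_*)\ge c>0$.*

*Proof.* Let $\nu_0=\chi\,dx$. By the definition of $U$,
$$U=\mathcal K(E\nu),\qquad \nu=\delta\sum_wr_w\,(S_w)_\#\nu_0 .$$
Since $\sum_wr_w=\sum_k(4\lambda)^k=1/\delta$, the measure $\nu$ is a probability measure. It is supported in the box $[-4/3,4/3]^2\times[-\eta,\eta]$, which each $S_i$ maps into itself. Also $U_i=\lambda\,\mathcal K(E\,(S_i)_\#\nu)$.

Put $k(x)=K(x)E$ and $\kappa(z)=s\big(k(\cdot+z)\otimes k\big)$. The integral defining $\kappa$ converges absolutely for $z\ne0$, and $\kappa$ is continuous there. By Fubini's theorem,
$$s_*=\lambda^2\sum_{i\ne j}\iint\kappa(S_jy-S_ix)\,d\nu(x)\,d\nu(y).$$
The arguments $z$ of $\kappa$ satisfy $4/3\le|z|\le4$ and $|z_3|\le\eta$. A calculation given in the Appendix shows that
$$\kappa(z)=\frac1{128\pi|z|}\qquad\text{when }z_3=0. \tag{9}$$
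The lemma follows by continuity. ∎

We now solve $g=\mathcal B(g,g)$. Write $g=g_*/s_*^2+h$. By (8) the equation becomes
$$Lh=s(h)^2g_*+\mathcal E(g,g),\qquad Lh=h-\frac{2s(h)}{s_*}\,g_* .$$
The operator $L$ is bounded uniformly in $\lambda$, and $L^2=I$. For small $\delta$, the contraction principle gives a solution with $\|h\|\le C\delta$. In particular $\|g\|\le C$ and $s(g)\ge c$.

Set
$$G=\delta^2g,\qquad u=\delta V[g]=\sum_w(\mathcal KG)_w .$$
Then (7) gives (2). By (4) with $\alpha=2$, we obtain $u\in L^2(\mathbb R^3)$ and the upper bound in (3).

The equation for $g$ says that $u\otimes u=G+\sum_iu_i\otimes u_i$. Iterating it, we find
$$u\otimes u=\sum_{|w|<k}G_w+\sum_{|w|=k}u_w\otimes u_w .$$
The $L^1$ norm of the last sum is at most $(4\lambda)^k\|u\|_2^2$, which tends to zero. Hence $u\otimes u=\sum_wG_w$ in $L^1$, and
$$\mathcal K(u\otimes u)=\sum_w(\mathcal KG)_w=u .$$
Thus $u$ is a very weak solution in all of $\mathbb R^3$. Outside $\Sigma$ it is locally bounded, and therefore smooth.

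It remains to prove the lower bound in (3). First,
$$\|u\|_2^2\ge s(u\otimes u)=s(G)\sum_wr_w=\delta s(g)\ge c\delta .$$
Let $Q=[-2,2]^3$ and $Q_w=S_wQ$, so that $Q_{wi}\subset Q_w$. By (2), the integral of $|u|^2$ outside $Q$ is at most $C\delta^2$. For small $\delta$ we obtain, after scaling,
$$\int_{Q_w}|u_w|^2\ge c\delta r_w .$$
On $Q_i$ we have $|u-u_i|\le|\mathcal KG|+\sum_{j\ne i}|u_j|\le C\delta d^{-1/2}$. Rescaling this and summing over the initial segments of $w$, we get $|u-u_w|\le C\delta(r_wd)^{-1/2}$ on $Q_w$. By (4),
$$\int_{Q_w}|u-u_w|^2\le C\delta^2r_w .$$
So $\int_{Q_w}|u|^2\ge c\delta r_w$ when $\delta$ is small. Each ball in (3) contains some $Q_w$ with $r_w\ge cr$, and (i) is proved.

For (ii), let $A$ be the least constant with $|u|\le A/d$. By (5),
$$|\mathcal K(u\otimes u)|\le \frac{CA^2}{(1-D)\,d}.$$
The field $u-\mathcal K(u\otimes u)$ solves the homogeneous Stokes system in $\mathbb R^3$ and decays at infinity, so it vanishes. Hence $A\le CA^2/(1-D)$. If $A<(1-D)/C$, this forces $A=0$. ∎

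## 4. Very weak solutions in dimension $n=2$.

**Theorem 2.** *Every very weak solution $u\in L^2_{\rm loc}(\Omega)$ of (1) in an open set $\Omega\subset\mathbb R^2$ is smooth.*

Once $u\in L^4_{\rm loc}$, the usual bootstrap applies. We prove this integrability for a slightly more general system, which is needed in Section 5.

**Proposition.** *Let $B\subset\mathbb R^2$ be a disc, $a\in C^1(\bar B)$, $v,F,h\in L^2(B)$ and $g\in L^1(B)$. Suppose that, for some distribution $p$,*
$$-\Delta v+\operatorname{div}(a\,v\otimes v)+\nabla p=\operatorname{div}F+g,\qquad\operatorname{div}v=h\qquad\text{in }B. \tag{10}$$
*Then $v\in L^4_{\rm loc}(B)$.*

The difficulty is that $\mathcal K$ does not map $L^1$ to $L^2_{\rm loc}$. We reduce regularity to a linear uniqueness statement and prove that by duality, a standard device (compare [LM]). The dual problem is solved in $L^\infty\cap\dot H^1$, the space familiar from the work of Bourgain and Brezis [BB].

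For a symmetric trace-free matrix $M$, the planar kernel is
$$K(x)M=\frac{(x\cdot Mx)\,x}{2\pi|x|^4}.$$
Consequently any three symmetric trace-free matrices satisfy
$$\int_{|x|=r}K(x)M\cdot\Psi\,K(x)M'\,ds=0. \tag{11}$$
Indeed, on the circle the integrand is a multiple of $(x\cdot Mx)(x\cdot\Psi x)(x\cdot M'x)$, and each factor changes sign under rotation by $\pi/2$. This is the planar counterpart of (9).

Let $X$ be the Banach space of symmetric trace-free matrix fields on $\mathbb R^2$ with
$$\|\Phi\|_X=\|\Phi\|_\infty+\|\nabla\Phi\|_2<\infty .$$
For a compactly supported vector field $f$, define the symmetric trace-free field $\mathcal K^*f$ by
$$M:\mathcal K^*f(y)=\int K(x-y)M\cdot f(x)\,dx\qquad\text{for all symmetric }M.$$

*Lemma 4.* *Let $z\in L^2$ be supported in $B_1$. Suppose that $z=\mathcal K\mu+b$, where $\mu\in L^1(\mathbb R^2)$ is symmetric and $b\in L^4(\mathbb R^2)$. Then the operator $A\Phi=\mathcal K^*(\Phi z)$ satisfies*
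$$\|A\Phi\|_X\le C\big(\|z\|_2+\|\mu\|_1+\|b\|_4\big)\|\Phi\|_X .$$

*Proof.* The operator $\nabla\mathcal K^*$ is bounded on $L^2$, so $\|\nabla A\Phi\|_2\le C\|\Phi\|_\infty\|z\|_2$. The bound for $|A\Phi(y)|$ is immediate if $|y|\ge2$.

Let $|y|<2$ be a point with $\int|z(x)||x-y|^{-1}dx<\infty$. Almost every point has this property. Let $M$ be symmetric and trace-free with $|M|=1$, and write $k(x)=K(x-y)M$. Denote by $\bar\Phi(x)$ the mean of $\Phi$ over the circle with center $y$ passing through $x$. With all integrals taken over $B(y,3)$,
$$M:A\Phi(y)=\int k\cdot(\Phi-\bar\Phi)z+\int k\cdot\bar\Phi\,b+\int k\cdot\bar\Phi\,\mathcal K\mu . \tag{12}$$
The Poincaré inequality on circles gives $\int|\Phi-\bar\Phi|^2|x-y|^{-2}\le\|\nabla\Phi\|_2^2$. So the first term is at most $C\|\nabla\Phi\|_2\|z\|_2$. The second is at most $C\|\Phi\|_\infty\|b\|_4$.

For the third term, define
$$I(r,\zeta)=\sup\Big|\int_{|x|=r}K(x)M\cdot\Psi\,K(x-\zeta)M'\,ds\Big|,$$
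with the supremum over symmetric trace-free $M,\Psi,M'$ of unit norm. By (11), $I(r,\zeta)\le C|\zeta|r^{-2}$ for $r>2|\zeta|$. Also
$$\int_0^{2|\zeta|}I(r,\zeta)\,dr\le C\int_{|x|<2|\zeta|}\frac{dx}{|x||x-\zeta|}\le C .$$
Thus $\int_0^\infty I(r,\zeta)\,dr\le C$ uniformly in $\zeta$.

Since $|K|*|\mu|$ is locally integrable, Fubini's theorem applies on almost every circle around $y$. On each such circle $\bar\Phi$ is constant. Hence the third term in (12) is at most
$$\|\Phi\|_\infty\int|\mu(y')|\int_0^\infty I(r,y'-y)\,dr\,dy'\le C\|\Phi\|_\infty\|\mu\|_1 .\qquad∎$$

**Proof of the Proposition.** Fix a point of $B$, move it to the origin, and replace $v$ by $\rho v(\rho x)$ with $\rho$ small. We may then assume that (10) holds in $B_4$, and that there
$$\|v\|_2+\|F\|_2+\|h\|_2+\|g\|_1\le\varepsilon ,$$
with $\varepsilon$ as small as we wish. The $C^1$ norm of $a$ does not increase, and constants may depend on it.

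Let $\mu_0=a\,v\otimes v\,1_{B_4}$ and $b_0=v-\mathcal K\mu_0$. Then $\|b_0\|_{L^1(B_4)}\le C\varepsilon$, and $b_0$ solves the linear Stokes system in $B_4$ with data $F,g,h$. The volume potentials of these data have norm at most $C\varepsilon$ in $L^4(B_4)$. What remains of $b_0$ after subtracting them is biharmonic. Therefore $\|b_0\|_{L^4(B_1)}\le C\varepsilon$.

For $\psi\in C^1_c(B_1)$ we have, in all of $\mathbb R^2$,
$$\psi v=\mathcal K(\psi\mu_0)+b_\psi,\qquad b_\psi(x)=\psi(x) b_0(x)+\int\big(\psi(x)-\psi(y)\big)K(x-y)\mu_0(y)\,dy. \tag{13}$$
The last integral is at most $C\|\psi\|_{C^1}\varepsilon^2/(1+|x|)$. So $\|b_\psi\|_4\le C\|\psi\|_{C^1}\varepsilon$.

Fix cut-off functions $\psi,\psi'\in C_c^\infty(B_1)$, with $\psi=1$ near $0$ and $\psi'=1$ on the support of $\psi$. Put $z=a\psi'v$. By (13) with $a\psi'$ in place of $\psi$, Lemma 4 applies to $z$. For small $\varepsilon$ it gives $\|A\|_{X\to X}\le1/2$.

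Writing $\odot$ for the symmetrized tensor product, (13) also says that $W=\psi v$ solves the linear equation
$$W=\mathcal K(W\odot z)+b_\psi . \tag{14}$$
The Hardy–Littlewood–Sobolev inequality gives $\|\mathcal K(W\odot z)\|_4\le C\|z\|_2\|W\|_4$. So (14) also has a solution in $L^4(\mathbb R^2)$. The difference $W'$ of the two solutions belongs to $L^2_{\rm loc}$ and satisfies
$$W'=\mathcal K\sigma,\qquad\sigma=W'\odot z\in L^1 .$$

Let $\Phi\in X$, and let the subscript $t$ denote mollification at scale $t$. The field $(\Phi z)_t$ is bounded and compactly supported, so Fubini's theorem gives
$$\int W'\cdot(\Phi z)_t=\int\sigma:(A\Phi)_t .$$
As $t\to0$, the left side tends to $\int\sigma:\Phi$. Because $A\Phi$ is bounded, the right side tends to $\int\sigma:A\Phi$ by dominated convergence. Hence $\int\sigma:(I-A)\Phi=0$.

Since $I-A$ maps $X$ onto $X$, the trace-free part of $\sigma$ vanishes. Thus $W'=\mathcal K\sigma=0$, and $\psi v\in L^4$. This proves the Proposition, and with it Theorem 2. ∎

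## 5. $(-1)$-homogeneous very weak solutions.

We use two results of [Sv], namely Theorem 1 and the Corollary in Section 2 there. A non-zero smooth $(-1)$-homogeneous solution of (1) in $\mathbb R^3\setminus\{0\}$ is a Landau solution. No such solution is a very weak solution across the origin.

**Theorem 3.** *(i) A non-zero $(-1)$-homogeneous very weak solution in $\mathbb R^3\setminus\{0\}$ is a Landau solution. In particular, the only $(-1)$-homogeneous very weak solution in $\mathbb R^3$ is zero.*

*(ii) For every $n\ge4$ there is a non-zero $(-1)$-homogeneous very weak solution in $\mathbb R^n$.*

**Proof of (i).** Write $u=(v+fe)/|x|$, where $e=x/|x|$, the field $v$ is tangent to $S^2$, and $v,f\in L^2(S^2)$. The pressure exists as a distribution. After adding a constant it is $(-2)$-homogeneous, and we identify it with a distribution on $S^2$.

For any smooth $(-1)$-homogeneous field,
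$$|x|^3\operatorname{div}(u\otimes u)=\operatorname{div}(v\otimes v)+fv+\big(\operatorname{div}(fv)-|v|^2\big)e,$$
where the operators on the right act on $S^2$. By approximation this holds for $v,f\in L^2$. The linear terms are computed in [Sv, Appendix 1]. With $-\Delta_H$ denoting the Hodge Laplacian, we obtain in distributions
$$\begin{aligned}-\Delta_Hv+\operatorname{div}(v\otimes v)+fv+\nabla(p-2f)&=0,\\ -\Delta f+\operatorname{div}(fv)-|v|^2-2p&=0,\\ \operatorname{div}v+f&=0.\end{aligned} \tag{15}$$

Take local coordinates in which the metric is $a(y)\,dy^2$, and let $v^i$ be the vector components of $v$. Regard the first equation as an identity between one-forms. Its principal terms are
$$-\Delta_yv^i+\partial_j(a\,v^iv^j)+\partial_i(p-2f).$$
The other terms are of two kinds. Some are linear in $v$, of order at most one, with smooth coefficients. The rest are bounded by $C(|v|^2+|f||v|)$. Also $\partial_iv^i\in L^2$ by the third equation. So the system has the form (10), and the Proposition gives $v\in L^4(S^2)$.

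Now $v\otimes v\in L^2$ and $fv\in L^{4/3}$. Linear Stokes theory gives $v\in W^{1,2}$ and $p\in L^2$. In particular $v\in L^q$ for all $q<\infty$. The second equation of (15) then gives $f\in W^{1,q}$ for all $q<2$. Hence $u\in L^q_{\rm loc}(\mathbb R^3\setminus\{0\})$ for all $q<\infty$. So $u$ is smooth away from the origin, and the results of [Sv] apply. ∎

**Proof of (ii).** It suffices to treat $n=4$, since a solution can be extended trivially in further variables. We place a small copy of the solution of Theorem 1 on $S^3$ and then correct the errors due to curvature.

We first need bounds for $\nabla u$ and $p$. Since $D<1$, we have $u\otimes u\in L^q(\mathbb R^3)$ for some $q>1$. By the Calderón–Zygmund estimate, $\nabla u$ and $p$ belong to $L^q$. Interior estimates on $B(x,d/2)$, together with (2), give
$$|\nabla u|+d\,|\nabla p|\le Cd^{-2}(1+d)^{-1}.$$
In particular $p\to0$ at infinity. Integrating $\nabla p$ along the vertical ray from $x$ leading away from the plane of $\Sigma$, we also get $|p|\le Cd^{-2}(1+d)^{-1}$.

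For small $\tau$, replace $u$, $p$ and $\Sigma$ by $\tau^{-1}u(y/\tau)$, $\tau^{-2}p(y/\tau)$ and $\tau\Sigma$, and let $d$ now be the distance to $\tau\Sigma$. Then
$$|u|\le\frac{C\delta\tau}{d(\tau+d)},\qquad|\nabla u|+|p|+|u|^2\le Cm,\qquad m=\frac\tau{d^2(\tau+d)} .$$

Let $\sigma:\mathbb R^3\to S^3$ be inverse stereographic projection and $\gamma$ its conformal factor, so that the vectors $t_i=\partial_i\sigma/\gamma$ are orthonormal. Choose $\psi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. At $x=r\sigma(y)\in\mathbb R^4$ define
$$z=\frac\psi{r\gamma}\sum_iu_it_i,\qquad\tilde p=\frac{\psi\,p}{(r\gamma)^2},$$
and put
$$g=-\Delta z+\operatorname{div}(z\otimes z)+\nabla\tilde p,\qquad h=\operatorname{div}z .$$

The terms of $g$ which contain $\nabla^2u$, $\nabla p$ or $\nabla(u\otimes u)$ add up to
$$(r\gamma)^{-3}\sum_i\big[\psi(-\Delta u+\nabla p)+\psi^2\operatorname{div}(u\otimes u)\big]_i\,t_i .$$
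By (1), the bracket equals $(\psi^2-\psi)\operatorname{div}(u\otimes u)$, which is supported where $d\ge1/4$. The other terms of $g$ are smooth multiples of $u$, $\nabla u$, $p$ and $u\otimes u$. Similarly, the derivatives of $u$ cancel in $h$. Thus $g$ and $h$ are functions, homogeneous of degrees $-3$ and $-2$, supported in the cone over $\sigma(B_1)$. On $S^3$ they satisfy
$$|g|\le Cm,\qquad|h|\le C|u|\le C\tau^{1/2}d^{-3/2}.$$
These identities hold across the origin as well, because no non-zero distribution supported at $0\in\mathbb R^4$ is homogeneous of degree greater than $-4$.

The field $z+v$ is a very weak solution in $\mathbb R^4$ provided that
$$v=\mathcal K(z\otimes v+v\otimes z+v\otimes v)+v_0,\qquad v_0=-\mathcal G*g-\nabla\Delta^{-1}h. \tag{16}$$
Here $\mathcal G$ is the fundamental solution of the Stokes system, and $|\mathcal G(x)|\le C|x|^{-2}$. We solve (16) among $(-1)$-homogeneous fields with the norm
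$$\|v\|_*=\operatorname{ess\,sup}_{S^3}\ \tilde d^{\,1/2}|v|,\qquad\tilde d=\operatorname{dist}(\cdot,\sigma(\tau\Sigma)).$$

For $x,x'\in S^3$ we have
$$\int_0^\infty\frac{r\,dr}{|x-rx'|^3}\le\frac C{|x-x'|^2},\qquad\int_0^\infty\frac{dr}{|x-rx'|^2}\le\frac C{|x-x'|}.$$
So the convolutions in (16) are dominated by potentials on $S^3$. Estimate (5) is scale-invariant and $\sigma$ is bi-Lipschitz on $B_1$. Hence (5) with $\alpha=3/2$ holds on $S^3$ for $\tilde d$, uniformly in $\tau$ and $\lambda$. It follows that
$$\|\mathcal K(z\odot v)\|_*\le C\delta\|v\|_*,\qquad\|\mathcal K(v\otimes v')\|_*\le C\|v\|_*\|v'\|_*,\qquad\|\nabla\Delta^{-1}h\|_*\le C\tau^{1/2}.$$

It remains to estimate $\mathcal G*g$. By (4) and the bound $m\le\tau d^{-3}$, for $\rho\ge d(y)/2$ we have
$$\int_{B(y,\rho)}m\le C_\lambda\min\{\rho,\ \tau\log(2+\rho/\tau)\}\le C_\lambda(\tau\rho)^{1/2}.$$
Splitting into the ball $B(y,d(y)/2)$ and dyadic annuli, we obtain
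$$\int\frac{m(y')}{|y-y'|}\,dy'\le C_\lambda\Big(\frac{\tau}{d(y)}\Big)^{1/2}.$$
Therefore $\|v_0\|_*\le C_\lambda\tau^{1/2}$.

We fix $\delta$ small and then take $\tau$ small. The contraction principle solves (16). On small balls of radius $\rho$ in $S^3$ centered on $\sigma(\tau\Sigma)$, we have $\int|z|^2\ge c\delta\rho$ by (3), while $\int|v|^2\le C\rho^2$ by (4). Hence $z+v\ne0$. ∎

## 6. Open problems.

The construction of Section 3 is perturbative, and it works only for dimensions close to $1$.

*For which $D<1$ is there a very weak solution in $\mathbb R^3$, bounded by $C/\operatorname{dist}(x,\Sigma)$, whose singular set $\Sigma$ is non-empty and has dimension $D$?*

The proof of Theorem 1(ii) shows that, for Cantor sets like ours, the constant $C$ cannot be small when $D$ stays away from $1$. The extreme case $\Sigma=\{0\}$ is the question asked in [Sv]. That question, the conjectured classification of solutions bounded by $C/|x|$ in $\mathbb R^3\setminus\{0\}$, and the half-space problem of [Sv, Section 7] are not resolved here.

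The solutions of Theorem 1 have infinite Dirichlet integral, and so do their trivial extensions to higher dimensions, even locally. They therefore say nothing about the regularity of $W^{1,2}$ solutions in dimension five.

## Appendix.

We prove (9). With $\zeta=\xi/|\xi|$, the Fourier transform of $k=KE$ is
$$\hat k(\xi)=-i|\xi|^{-1}\zeta_3\,(e_3-\zeta_3\zeta).$$
Consequently
$$\hat\kappa=|\hat k_3|^2-\tfrac12\big(|\hat k_1|^2+|\hat k_2|^2\big)=|\xi|^{-2}P(\zeta_3),\qquad P(t)=t^2(1-t^2)\big(1-\tfrac32t^2\big).$$
We invert in polar coordinates. Since $P$ is even, the radial integral contributes $\pi\delta_0(\zeta\cdot z)$, where $\delta_0$ is the Dirac mass. Therefore
$$\kappa(z)=\frac1{8\pi^2|z|}\int_{\{\zeta\in S^2:\ \zeta\cdot z=0\}}P(\zeta_3)\,ds .$$
If $z_3=0$, this great circle passes through the poles, and $\zeta_3=\cos\theta$ on it. The mean values of $\cos^2\theta\sin^2\theta$ and $\cos^4\theta\sin^2\theta$ are $1/8$ and $1/16$. So $P$ has mean $\frac18-\frac3{32}=\frac1{32}$ on the circle, and $\kappa(z)=1/(128\pi|z|)$.
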